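\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lap}{\mathbf{L}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\title[Switch chains at the Erd\H{o}s--Sachs girth bound]{Mixing Times of Switch Chains\\ at the Erd\H{o}s--Sachs Girth Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s and Sachs showed that there are $d$-regular graphs on $n$ vertices with no cycle of length at most $g$ once $n$ exceeds a constant multiple of $(d-1)^{g-1}$. We study the switch chain on the set of all such graphs. It rewires two random edges and rejects any move that closes a short cycle. Our tools are an entropic form of Robertson's deep link expansion and a spectral estimate for the matrix that records which switches obstruct one another.

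We prove that the chain is irreducible with relaxation time $\Theta(m)$, where $m=dn/2$, whenever $n\ge C(d-1)^{g-1}$ for an absolute constant $C$. This gives a polynomial-time almost uniform sampler throughout the Erd\H{o}s--Sachs range, up to the value of $C$. For fixed $d$ that range is girth $\log_{d-1}n-O(1)$. When $n\ge C(d-1)^{g-1}\log^5n$, we prove that the mixing time is $\Theta(m\log m)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge3$, $g\ge3$ and $n$ be integers with $dn$ even, and put $m=dn/2$. Call a cycle \emph{short} if its length is at most $g$, and let $\mathcal G$ be the set of $d$-regular graphs on $\{1,\dots,n\}$ with no short cycle. Erd\H{o}s and Sachs~\cite{ES} found such graphs for $n$ of order $(d-1)^{g-1}$. Algebraic constructions reach larger girth for special values of $n$, but this bound is still the benchmark for combinatorial and probabilistic methods; see~\cite{LS}.

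The \emph{girth-constrained switch chain} $\mathbf S$ moves on $\mathcal G$ as follows. It holds with probability $1/2$. Otherwise it picks two distinct edges $uv,wz$ uniformly and proposes to replace them by $uw,vz$ or by $uz,vw$, with equal probabilities. It accepts if the result lies in $\mathcal G$. The kernel is symmetric, so the uniform law is stationary.

\begin{problem}\label{prob}
Can the uniform law on $\mathcal G$ be sampled efficiently all the way to the Erd\H{o}s--Sachs bound? Is $\mathbf S$ irreducible there, and how quickly does it mix?
\end{problem}

McKay, Wormald and Wysocka~\cite{MWW} enumerated $\mathcal G$ asymptotically when $(d-1)^{2g-1}=o(n)$, and Lu and Sz\'ekely~\cite{LuS} obtained related formulas from the local lemma. These formulas show that rejection sampling needs $\exp(\Theta((d-1)^g/g))$ trials, which for fixed $d$ is polynomial only when $g=O(\log\log n)$. Bayati, Montanari and Saberi~\cite{BMS} sample almost uniformly when the girth is constant and the degrees are not prescribed. Linial and Simkin~\cite{LS} reach girth $c\log_{d-1}n$ for every $c<1$ with a random greedy process, whose output is not known to be close to uniform. Without a girth constraint, polynomial mixing of the switch chain on regular graphs is due to Cooper, Dyer and Greenhill~\cite{CDG}. Robertson~\cite{Rob} recently proved the optimal $O(n\log n)$ bound for bounded degrees. Neither result applies to $\mathcal G$, which can occupy an $\exp(-n^{1-o(1)})$ fraction of the regular graphs.

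Our first result answers the sampling and irreducibility questions in Problem~\ref{prob} and determines the order of the spectral gap.

\begin{theorem}\label{thm:gap}
There is an absolute constant $C$ such that, if $n\ge C(d-1)^{g-1}$, then $\mathbf S$ is irreducible and
\[
\frac1{8m}\le 1-\lambda_2(\mathbf S)\le\frac2m .
\]
Consequently $\mathcal G$ can be sampled within total variation distance $\varepsilon$ of uniform in time polynomial in $n$ and $\log(1/\varepsilon)$.
\end{theorem}

A polylogarithmic factor of extra room determines the order of the mixing time as well.

\begin{theorem}\label{thm:mix}
There is an absolute constant $C$ such that, if $n\ge C(d-1)^{g-1}\log^5n$, then
\[
C^{-1}m\log m\le\tmix(\mathbf S)\le Cm\log m .
\]
\end{theorem}

The proofs of both theorems are completed in Section~\ref{sec:graphs}. For fixed $d$, Theorem~\ref{thm:mix} covers girth up to $\log_{d-1}n-O(\log\log n)$.

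We work with a lift of the chain. Attach $d$ \emph{stubs} to each vertex. A \emph{pairing} is a partition of the stubs into pairs. It defines a multigraph, in which loops and double edges count as cycles of lengths $1$ and $2$. Let $\Omega$ be the set of pairings with no short cycle, and regard its members as the facets of a simplicial complex. A face $\sigma$ with $m-k$ pairs has \emph{depth} $k$, and the $2k$ stubs it leaves unpaired are \emph{free}. Its \emph{link} is identified with $\Omega_\sigma=\{x\in\Omega:\sigma\subseteq x\}$ and carries the uniform measure $\mu_\sigma$, with expectation $\E_\sigma$.

A transposition $\tau$ of two stubs acts on pairings. It is \emph{valid} at $x$ if $\tau x\in\Omega$. Write $\nabla_\tau f(x)=f(\tau x)-f(x)$, and define
\[
\Lap_\sigma f(x)=-\sum_{\tau}\nabla_\tau f(x),\qquad
I_\sigma(f)=\E_\sigma[(\Lap_\sigma f)\log f],
\]
where the sum is over the valid transpositions of free stubs. We drop the subscript when $\sigma=\varnothing$. A positive function is \emph{regular} if $f(\tau x)\le m^4f(x)$ for all such $x$ and $\tau$.

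The central idea of~\cite{Rob} is that a local-to-global argument can do without the shallow links, which may be disconnected. It suffices that links of large depth expand, and there the forbidden switches are a small perturbation of the unrestricted transposition walk. We prove an entropic version of this for the girth complex.

\begin{theorem}[Deep link expansion]\label{thm:deep}
There is an absolute constant $C$ for which the following holds. Let $\sigma$ have depth $k\ge Cg^2(d-1)^g\log^2m$, and let $f$ be a regular function on $\Omega_\sigma$ with mean $1$. For a pair $e$ of free stubs, let $\mu_e$ and $\nu_e$ be the probabilities that $e\in x$ under $\mu_\sigma$ and $f\mu_\sigma$. Then
\[
\textup{(i)}\quad \E_\sigma[f\log f]\le\frac{C\log m}{k}I_\sigma(f),\qquad
\textup{(ii)}\quad \sum_e\nu_e\log\frac{\nu_e}{\mu_e}\le\frac CkI_\sigma(f).
\]
\end{theorem}

Section~\ref{sec:deep} contains the proof. Part (i) loses a logarithm and part (ii) does not. Applying (ii) at every depth above a cutoff, and (i) only at the cutoff, gives the following.

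\begin{corollary}\label{cor:mlsi}
Under the hypothesis of Theorem~\ref{thm:mix}, every regular $f$ on $\Omega$ with mean $1$ satisfies $\E[f\log f]\le CI(f)/m$.
\end{corollary}

We deduce this in Section~\ref{sec:mixing}.

Theorem~\ref{thm:gap} has a further obstacle. A switch can obstruct about $g(d-1)^g$ other switches. An argument that bounds these interactions in absolute value therefore needs $g(d-1)^g\lesssim m$, and misses the Erd\H{o}s--Sachs bound by an unbounded factor. We show that the interaction matrix is close to a sum of tensor products of nonbacktracking walk matrices. On an expander, the negative part of that sum is smaller by a factor $g$. The remaining states are absorbed by a good set--bad set argument. As in~\cite{Rob}, this rests on a bound for the probability of the bad set that is uniform in the starting state.

Several other ideas are borrowed. The identity for linear statistics in Section~\ref{sec:deep}, with its split into valid and invalid transpositions, is from~\cite{Rob}. Squaring a generator and regrouping its terms is the Bochner method of~\cite{BCDP}. Its three-particle form appears in~\cite{Cap}, and its entropic form in~\cite{CDP,EMT}. For the hard-core model, the role of the least eigenvalue of the conflict graph was identified in~\cite{CCCYZ} and explained by the Bochner method in~\cite{GJMPPS}. The restriction to regular functions follows Tikhomirov and Youssef~\cite{TY}. Summing entropy over depths is the martingale method of Lu and Yau~\cite{LY}, and integrating along the heat flow follows Otto and Villani~\cite{OV}. Our switching counts are in the style of~\cite{ES,MWW}, and the union bound for expansion is that of Bollob\'as~\cite{Bol}.

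We do not determine the mixing time between the hypotheses of Theorems~\ref{thm:gap} and~\ref{thm:mix}. There our bounds are $\Omega(m\log m)$ and $O(m^2\log m)$. Bipartite graphs and irregular degree sequences are other natural directions.

Section~\ref{sec:background} fixes notation and counts invalid switches. Section~\ref{sec:deep} treats deep links, Section~\ref{sec:gap} the spectral gap, and Section~\ref{sec:mixing} the mixing time on pairings. Section~\ref{sec:graphs} returns to graphs.

\section{Background and notation}\label{sec:background}

Put
\[
q=d-1,\qquad D=q^g,\qquad N=2m,\qquad \Lambda=\log m .
\]
The letters $C,c$ denote positive absolute constants that may change from line to line. We assume throughout that $D\le c_0N$ for a sufficiently small absolute constant $c_0$. This is the hypothesis of Theorem~\ref{thm:gap}. Mixing times are measured in total variation at distance $1/4$. We write $\Ent f=\E[f\log f]-\E f\log\E f$ and
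\[
\En_\sigma(f,h)=\E_\sigma[h\,\Lap_\sigma f]=\tfrac12\E_\sigma\sum_\tau\nabla_\tau f\,\nabla_\tau h,
\qquad \Gamma h=\sum_\tau(\nabla_\tau h)^2 .
\]
Unless stated otherwise, such sums run over valid transpositions of free stubs.

We use two published facts about graphs. The first combines Cheeger's inequality (see~\cite{LPW}) with its analogue for the least eigenvalue~\cite{Tre}. The second follows from the Moore bound for irregular graphs~\cite{AHL}.

\begin{theorem}\label{thm:cheeger}
Let $A$ be the adjacency matrix of a $d$-regular graph on $n$ vertices. Suppose $A/d$ has norm at least $1-\delta^2/2$ on the orthogonal complement of the constants. Then there is a nonempty vertex set $U$ such that either
\begin{enumerate}
\item[(a)] $|U|\le n/2$ and $U$ spans at least $(1-\delta)d|U|/2$ edges, or
\item[(b)] $U$ splits into two parts joined by at least $(1-\delta)d|U|/2$ edges.
\end{enumerate}
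\end{theorem}

\begin{theorem}\label{thm:moore}
A graph with average degree at least $5/2$ and no short cycle has at least $(3/2)^{\lfloor g/2\rfloor}$ vertices.
\end{theorem}

Fix a pairing $x$, and write $\bar a$ for the partner of the stub $a$. The transposition $\theta_{ab}$ of $a$ and $b$ is \emph{trivial} at $x$ if $b=\bar a$. Otherwise it replaces the \emph{old pairs} $\{a,\bar a\},\{b,\bar b\}$ by the \emph{new pairs} $\{a,\bar b\},\{b,\bar a\}$. Each pair outside $x$ is created by exactly two transpositions, and they have the same outcome. Two distinct transpositions \emph{overlap} if they share a stub, and are \emph{disjoint} otherwise. Two transpositions \emph{touch} at $x$ if some pair of $x$ meets both.

A \emph{walk of length $i$ from $a$ to $b$} is a sequence of stubs
\[
a=t_0,\ s_1,\ t_1,\ \dots,\ s_i,\ t_i,\ s_{i+1}=b
\]
in which $t_j$ and $s_{j+1}$ are distinct stubs at one vertex, and $\{s_j,t_j\}\in x$ for $1\le j\le i$. Exactly $q^{i+1}$ walks of length $i$ start at each stub. Let $\dist(a,b)$ be the least length of a walk from $a$ to $b$.

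For distinct pairs $E,F\in x$, let $\dist(E,F)$ be the least distance between their stubs. This is the graph distance between the two edges. At most $4q^{i+1}$ pairs lie within distance $i$ of a given pair. Suppose we choose two pairs in turn, each measured from a specified earlier pair, and the two distances have sum at most $t$. Then
\begin{equation}\label{eq:two}
\text{the number of choices is at most }C(t+1)q^{t+2}.
\end{equation}
If $x\in\Omega$, any set of at most $g$ of its edges is a forest. In particular, a nonbacktracking walk with at most $g$ edges is a path.

Call $b$ \emph{close} to $a$ if the two stubs lie in the same pair or in pairs at distance less than $g$. At most $8D+2\le9D$ stubs are close to $a$.

\begin{lemma}\label{lem:switch}
Let $x$ be any pairing, and suppose $b$ is not close to $a$. If a short cycle of $\theta_{ab}x$ contains a new pair, then its length is the sum of the lengths of two cycles of $x$, one through each old pair. In particular, at $x\in\Omega$ at most $9D$ transpositions moving $a$ are invalid.
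\end{lemma}

\begin{proof}
Delete the new pairs from the cycle. What remains is one or two walks in $x$ of length less than $g$, and none of them can join the two old pairs. Hence there are two walks, joining $a$ to $\bar a$ and $b$ to $\bar b$. Close them up with the old pairs.
\end{proof}

For $x\in\Omega$ and $\tau,\tau'$ valid at $x$, put $\chi_x(\tau,\tau')=1$ if they are disjoint and $\tau\tau'x\notin\Omega$, and $\chi_x(\tau,\tau')=0$ otherwise. This matrix is symmetric and vanishes on trivial transpositions.

Let $\tau,\tau'$ be nontrivial, with old pairs $E_1,E_2$ and $F_1,F_2$. A \emph{bridge} between them consists of a new pair $\{a,b\}$ of $\tau$ with $a\in E_1$, and an ordered new pair $(a',b')$ of $\tau'$, such that
\[
\dist(a,a')+\dist(b,b')\le g-2 .
\]
Let $w_x(\tau,\tau')\le8$ be the number of bridges. This matrix is also symmetric. When $\tau,\tau'$ do not touch, put
\[
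\ell(\tau,\tau')=\min\{\dist(E_1,F_1)+\dist(E_2,F_2),\ \dist(E_1,F_2)+\dist(E_2,F_1)\}.
\]
A bridge forces $\ell(\tau,\tau')\le g-2$.

\begin{lemma}\label{lem:conflict}
Suppose $\chi_x(\tau,\tau')=1$ and $\tau,\tau'$ do not touch. Then either they have a bridge, or
\[
\ell(\tau,\tau')\le g-3-\min\{\dist(E_1,E_2),\dist(F_1,F_2)\}.
\]
Each row of $\chi_x$ has at most $CgD$ nonzero entries, of which at most $36D$ correspond to touching transpositions.
\end{lemma}

\begin{proof}
Take a short cycle of $\tau\tau'x$. It contains a new pair of each transposition, because $\tau x,\tau'x\in\Omega$. Deleting its new pairs leaves walks in $x$. None of these joins the two stubs of an old pair, since $x\in\Omega$.

The cycle cannot contain all four new pairs. If it did, the walks and the four old pairs would form closed nonbacktracking walks in $x$ of total length at most $g$. If it contains two new pairs, we have a bridge. Otherwise it contains three, say both new pairs of $\tau'$ and one of $\tau$. One walk then joins $F_1$ to $F_2$. The other two join $E_1,E_2$ to the remaining stubs of $F_1,F_2$, one each. This gives the inequality.

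In all cases $\ell\le g-2$, so \eqref{eq:two} bounds the number of non-touching entries. A touching $\tau'$ with $\chi_x(\tau,\tau')=1$ moves one of four given stubs and is invalid at $\tau x$. Lemma~\ref{lem:switch} bounds their number.
\end{proof}

Two distinct transpositions generate a group whose Cayley graph, with respect to the transpositions it contains, is a $4$-cycle if they are disjoint and $K_{3,3}$ if they overlap. Call $(\tau,\tau')$ \emph{complete} at $x$ if the orbit of $x$ under this group lies in $\Omega$. The set of such $x$ is invariant under the group. A sum over that set can therefore be averaged over the group, and evaluated using the function $\gamma\mapsto f(\gamma x)$ on the Cayley graph. We call this \emph{orbit averaging}.

Let $\tau=\theta_{ab}$ be valid at $x$. The orbit of $x$ under the permutations of $\{a,b,s\}$ consists of $x$, $\tau x$ and their images under $\theta_{as}$ and $\theta_{bs}$. By Lemma~\ref{lem:switch},
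\begin{equation}\label{eq:triples}
\text{this orbit lies in $\Omega$ for all but at most $36D$ stubs $s$.}
\end{equation}
Thus at most $72D$ overlapping $\tau'$, and at most $CgD$ valid $\tau'$ in all, are incomplete with $\tau$ at $x$.

\section{Deep link expansion}\label{sec:deep}

Throughout this section $\sigma$ is a face of depth $k$, and we omit it from $\E,\En,\Lap,I$ and $\mu$. Theorem~\ref{thm:deep} rests on two lemmas. The first says that the heat flow in a deep link dissipates entropy at nearly the optimal rate. The second says that no admissible pair is unusually rare.

\begin{lemma}\label{lem:decay}
Let $k\ge CgD\Lambda$, let $f$ be regular with mean $1$, and put $f_t=e^{-t\Lap}f$. Then $f_t\to1$ and $I(f_t)\le e^{-ckt/\Lambda}I(f)$.
\end{lemma}

\begin{lemma}\label{lem:marginal}
Let $k\ge 20gD$, and let $e$ be a pair of free stubs with $\mu_e>0$. Then $1/(8k)\le\mu_e\le1/k$. For any density $f$, the probability that $e\in x$ under $f_t\mu$ is at most $\max\{\nu_e,1/k\}$ for all $t\ge0$.
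\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:deep}, given Lemmas~\ref{lem:decay} and~\ref{lem:marginal}]
Part (i) follows from $\Ent f=\int_0^\infty I(f_t)\,dt$.

For (ii), put $\rho_e=\nu_e/\mu_e$, ignoring pairs with $\mu_e=0$. Both families of marginals sum to $k$, so the left side of (ii) is
\[
\sum_e\mu_e(\rho_e\log\rho_e-\rho_e+1).
\]
We split this sum at $\rho_e=16$.

Suppose $\rho_e>16$. Then $k\nu_e>2$ and $\rho_e\le8k\nu_e\le(k\nu_e)^4$. Write $\nu=f\mu$, and sum over all $(x,\tau)$ such that $e\in x$ and $\tau$ is valid and removes $e$. Each such $x$ occurs at least $2(2k-2-9D)\ge2k$ times, and each value of $\tau x$ occurs at most twice. The function $(a,b)\mapsto(a-b)\log(a/b)$ is convex and homogeneous of degree one, so
\[
\sum(\nu(x)-\nu(\tau x))\log\frac{\nu(x)}{\nu(\tau x)}\ge(2k\nu_e-2)\log(k\nu_e)\ge k\nu_e\log(k\nu_e).
\]
Each $(x,\tau)$ removes at most two pairs, so the left sides have total at most $4I(f)$. The terms with $\rho_e>16$ therefore contribute at most $16I(f)/k$.

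The other terms contribute at most $X=\sum_e\mu_ez_e^2$, where $z_e=\rho_e-1$ if $\mu_e>0$ and $\rho_e\le16$, and $z_e=0$ otherwise. On all pairings containing $\sigma$, define
\[
G(x)=\sum_{e\in x\setminus\sigma}z_e,\qquad A(x)=\sum_{e\in x\setminus\sigma}z_e^2+\frac1k\sum_ez_e^2 .
\]
Then $X=\E[fG]-\E G$, and Lemma~\ref{lem:marginal} gives
\begin{equation}\label{eq:A}
\E[f_tA]\le24X\qquad(t\ge0).
\end{equation}
A free pair of $x$ is removed by $4k-4$ transpositions, and any other pair is created by two. Summing over all transpositions of free stubs, valid or not, we get
\begin{equation}\label{eq:linear}
-\sum_{\text{all }\tau}\nabla_\tau G=(4k-2)G-2\sum_ez_e,
\qquad \sum_{\text{all }\tau}(\nabla_\tau G)^2\le CkA .
\end{equation}
Let $R_{\tau}(x)$ equal $-\nabla_\tau G(x)$ if $\tau$ is invalid at $x$, and $0$ otherwise. Put $R=\sum_\tau R_\tau$. The left side of the first identity is $\Lap G+R$, so
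\begin{equation}\label{eq:stein}
(4k-2)X=\En(f,G)+\E[fR]-\E R=\En(f,G)+\int_0^\infty\En(f_t,R)\,dt .
\end{equation}

We claim that
\begin{equation}\label{eq:gammaR}
\Gamma R\le Cg^2Dk^2A .
\end{equation}
Fix $x$. For nontrivial valid $\tau$, write $\nabla_\tau R=\sum_{\tau'}\nabla_\tau R_{\tau'}$. If $\tau'$ touches $\tau$, its term vanishes unless $\tau'$ is invalid at $x$ or at $\tau x$. If it does not touch $\tau$, its term vanishes unless it is valid at exactly one of $x,\tau x$, and then the term is $\pm\nabla_{\tau'}G(x)$. By Lemmas~\ref{lem:switch} and~\ref{lem:conflict}, at most $CgD$ terms are nonzero. Hence
\[
\Gamma R\le CgD\sum_{\tau,\tau'}(\nabla_\tau R_{\tau'})^2 .
\]
For a fixed $\tau'$, at most $Cgk$ non-touching $\tau$ change its validity. If $\tau'$ is valid at $x$, this is Lemma~\ref{lem:conflict}. If it is invalid, $\tau$ must move a stub of a fixed short cycle of $\tau'x$. By \eqref{eq:linear}, the non-touching terms sum to at most $Cgk^2A$.

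A touching $(\tau,\tau')$ involves at most three pairs of $x$. Its term is at most $C\sum z_e^2$, summed over the pairs $e$ contained in their union. A given $e\in x$ arises $O(k^2)$ times, and a given $e\notin x$ arises $O(k)$ times. These terms sum to at most $Ck^2A$, which proves \eqref{eq:gammaR}.

The logarithmic mean is at most the arithmetic mean, so Cauchy--Schwarz gives $\En(f,h)^2\le I(f)\,\E[f\,\Gamma h]$ for every $h$. Apply this in \eqref{eq:stein}, and use \eqref{eq:A}, \eqref{eq:linear}, \eqref{eq:gammaR} and Lemma~\ref{lem:decay}:
\[
(4k-2)X\le C\sqrt{I(f)kX}+\frac{C\Lambda}{k}\sqrt{I(f)\,g^2Dk^2X}\le C\sqrt{I(f)kX}.
\]
The last step uses $k\ge g^2D\Lambda^2$. Thus $X\le CI(f)/k$.
\end{proof}

It remains to prove the two lemmas. We begin with connectivity, which needs less depth.

\begin{lemma}\label{lem:connected}
Let $\sigma$ be any partial pairing with no short cycle and with $2k\ge40D$ free stubs. Then $\Omega_\sigma$ is nonempty and is connected by valid transpositions of free stubs. One of its elements can be found in polynomial time.
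\end{lemma}

\begin{proof}
List the free stubs as $s_1,\dots,s_{2k}$. For $1\le l\le g$, let $\Omega(l,j)$ consist of the pairings containing $\sigma$ that have no cycle shorter than $l$ and no cycle of length $l$ through any of $s_1,\dots,s_j$. Every short cycle contains a free stub. These sets therefore form a decreasing sequence, with $\Omega(l,2k)=\Omega(l+1,0)$ for $l<g$. It starts with all pairings containing $\sigma$ and ends with $\Omega_\sigma$. The first set is connected.

Let $\Omega'=\Omega(l,j)$, $\Omega''=\Omega(l,j-1)$ and $a=s_j$. By Lemma~\ref{lem:switch}, switching two non-close stubs in a member of $\Omega''$ creates no cycle of length at most $l$. This has two consequences.
\begin{enumerate}
\item[(1)] For $x\in\Omega''$, we have $\theta_{ab}x\in\Omega'$ for all but at most $9D$ free stubs $b$.
\item[(2)] For $x\in\Omega'$ and free $b$, we have $\theta_{bs}x\in\Omega'$ for all but at most $9D$ free stubs $s$.
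\end{enumerate}
Repeated use of (1) constructs an element of $\Omega_\sigma$.

Assume that $\Omega''$ is connected. For $x\in\Omega''$, let $K(x)$ be the set of pairings $\theta_{ab}x$ that lie in $\Omega'$, and take $\theta_{ab}x\in K(x)$. By (1) and (2), for all but $18D+2$ free stubs $s$, both $\theta_{as}x$ and
\[
\theta_{bs}\theta_{ab}x=\theta_{ab}\theta_{as}x
\]
lie in $\Omega'$. The latter is adjacent to $\theta_{ab}x$ and to $\theta_{as}x$. Any two members of $K(x)$ have such an $s$ in common, so $K(x)$ lies in a single component $\kappa(x)$ of $\Omega'$.

If $x,\tau x\in\Omega''$, choose $b$ with $\theta_{ab}x,\theta_{ab}\tau x\in\Omega'$. These pairings differ by the transposition $\theta_{ab}\tau\theta_{ab}$, so $\kappa(x)=\kappa(\tau x)$. Thus $\kappa$ is constant. Every $x\in\Omega'$ belongs to $\kappa(x)$, so $\Omega'$ is connected.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:marginal}]
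The chain generated by $-\Lap$ creates $e$ at rate at most $2$ and removes it at rate at least $2k$. The probability $p(t)$ that $e$ is present therefore satisfies $p'\le2-2kp$. This gives both upper bounds.

Write $e=\{a,b\}$. We first show that $\mu(\dist(a,b)<g)\le 1/4$. For $x$ in this event, a shortest walk from $a$ to $b$ uses a free pair $\{s,t\}$, since $\sigma\cup\{e\}$ has no short cycle. Switch $s$ with any of at least $k$ free stubs that are not close to it. The result $y$ lies in $\Omega_\sigma$. It contains walks from $a$ to $s$ and from $b$ to $t$ of total length at most $g-2$. Given $y$, there are at most $2gD$ choices for $(s,t)$, and each determines $x$ and the switch. The event has probability at most $2gD/k\le1/4$.

So with probability at least $1/2$ we have $e\notin x$ and $\dist(a,b)\ge g$. For such $x$, let $y=\theta_{a\bar b}x$, with new pairs $e$ and $\{\bar a,\bar b\}$. Every short cycle of $y$ contains $\{\bar a,\bar b\}$. Choose a free stub $s\notin e$ that is not close to $\bar a$ in $y$; there are at least $k$ choices. The pair of $s$ lies on no short cycle of $y$. By Lemma~\ref{lem:switch}, $\theta_{\bar as}y$ lies in $\Omega_\sigma$, and it contains $e$. This pairing and the stubs $\bar a,\bar b$ determine $x$ and $s$. Hence $k/2\le4k^2\mu_e$.
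\end{proof}

For Lemma~\ref{lem:decay} we need a computation on the two Cayley graphs. For a positive function $f$ on a graph, and neighbors $y,z$ of a vertex $x$, put
\[
Q_x(y,z)=(f(y)-f(x))\log\frac{f(z)}{f(x)}+\frac{(f(y)-f(x))(f(z)-f(x))}{f(x)} .
\]
Let $Q$ be the sum of $Q_x(y,z)$ over all $x$ and all ordered pairs of distinct neighbors of $x$.

\begin{lemma}\label{lem:local}
On a $4$-cycle, $Q\ge0$. On $K_{3,3}$, $Q\ge c\sum_{xy}(\sqrt{f(x)}-\sqrt{f(y)})^2$, where the sum is over edges.
\end{lemma}

\begin{proof}
Let $\varphi(r)=r-1+e^{-r}$, so that $\varphi(r)\ge\frac13\min\{r^2,1\}$. On a $4$-cycle with successive values $f_1,\dots,f_4$, expanding and collecting terms gives
\begin{equation}\label{eq:square}
Q=2(f_1+f_3)\varphi(r)+2(f_2+f_4)\varphi(-r),\qquad r=\log\frac{f_1f_3}{f_2f_4}.
\end{equation}
In $K_{3,3}$, each path of length two lies in exactly two $4$-cycles. So $Q$ is half the sum of \eqref{eq:square} over the nine $4$-cycles.

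Call the parts $\{a_1,a_2,a_3\}$ and $\{b_1,b_2,b_3\}$, and normalize so that $\max f=f(a_1)=1$. Put $u=\log f$, $\omega=\min\{1,-\min u\}$ and $\eta=\omega/20$. The sum over edges is at most $9\omega^2$, so it suffices to prove $Q\ge c\omega^2$.

The $4$-cycles through $a_1$ have $r=u(a_i)-u(b_j)-u(b_l)$, with $i\in\{2,3\}$ and $j\ne l$. If one of them has $|r|\ge\eta$, then $Q\ge\eta^2/3$. Suppose none does, and put $s=-u(a_3)$. Comparing these six quantities gives
\[
u(a_2)\ge-s-2\eta,\qquad u(b_j)\ge-(s+3\eta)/2 ,
\]
and hence $s\ge\omega-3\eta$. The cycle $a_2b_1a_3b_2$ has $|r+s|\le\eta$, so $r\le-\omega/2$. Therefore
\[
Q\ge e^{-s}\varphi(r)\ge e^{-\eta}\bigl(1-(1-r)e^{r}\bigr)\ge c\omega^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Convergence follows from Lemma~\ref{lem:connected}. The matrix $\mathbf P=\mathbf I-\Lap/(2k(k-1))$ is stochastic and commutes with $e^{-t\Lap}$. The inequality $\mathbf Pf\le m^4f$ therefore persists for $f_t$. It follows that $|\nabla_\tau\log f_t|\le7\Lambda$ for every valid $\tau$.

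From now on write $f$ for $f_t$. Since $s\le(2+s)(1-e^{-s/2})$ for $s\ge0$, neighboring values $a\ge b$ of $f$ satisfy
\begin{equation}\label{eq:log}
\log(a/b)\le C\Lambda\bigl(1-\sqrt{b/a}\bigr).
\end{equation}
In particular, $I(f)\le C\Lambda\,\E\,\Gamma\sqrt f$. Differentiating gives
\[
-\frac{d}{dt}I(f)=\E\Bigl[\Lap f\cdot\Lap\log f+\frac{(\Lap f)^2}{f}\Bigr]=\E\sum_{\tau,\tau'}Q_x(\tau x,\tau'x).
\]
The terms with $\tau=\tau'$ are nonnegative. By orbit averaging and Lemma~\ref{lem:local}, the complete disjoint terms have nonnegative sum. By the same argument and \eqref{eq:triples}, the complete overlapping terms sum to at least $c(2k-2-36D)\,\E\,\Gamma\sqrt f$.

Consider an incomplete term, and put $a=f(x)$. It is nonnegative unless the two neighboring values satisfy $b>a>b'$. In that case, in either order, it is at least $-2(b-a)\log(a/b')$. Put $\beta=\sqrt{b/a}-1$ and $\gamma=1-\sqrt{b'/a}\le1$. By \eqref{eq:log},
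\[
(b-a)\log(a/b')\le C\Lambda a(\beta^2+2\beta)\gamma\le C\Lambda\bigl((\nabla_\tau\sqrt f)^2+(\nabla_{\tau'}\sqrt f)^2\bigr).
\]
Each $\tau$ is incomplete with at most $CgD$ others at $x$. Altogether,
\[
-\frac d{dt}I(f)\ge(ck-CgD\Lambda)\,\E\,\Gamma\sqrt f\ge\frac{ck}{\Lambda}I(f).\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{thm:deep}.

\section{Spectral gaps on pairings}\label{sec:gap}

We now take $\sigma=\varnothing$ and assume only that $D\le c_0N$.

\begin{theorem}\label{thm:pairing-gap}
The kernel of $\Lap$ consists of the constants, and every other eigenvalue is at least $N/4$.
\end{theorem}

Fix $f:\Omega\to\mathbb R$. Let $h_\tau(x)=\nabla_\tau f(x)$ if $\tau$ is valid at $x$, and $h_\tau(x)=0$ otherwise. Put
\[
\mathcal D=\sum_\tau\E h_\tau^2=2\En(f,f),\qquad
\mathcal H_\tau=\E\sum_{\tau'}(\nabla_{\tau'}\nabla_\tau f)^2,\qquad \mathcal H=\sum_\tau\mathcal H_\tau .
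\]
Here $\tau$ ranges over all transpositions, and the sum defining $\mathcal H_\tau$ is over those $\tau'$ that are disjoint from $\tau$ and complete with it at $x$. The first step isolates the effect of the obstructions.

\begin{lemma}\label{lem:bochner}
We have $\displaystyle \E(\Lap f)^2\ge\frac N4\mathcal D+\frac14\mathcal H+\E\sum_{\tau,\tau'}\chi_x(\tau,\tau')h_\tau h_{\tau'}$.
\end{lemma}

\begin{proof}
Expand $(\Lap f)^2=\sum_{\tau,\tau'}h_\tau h_{\tau'}$, discard the diagonal, and use orbit averaging. On a $4$-cycle, the products $\nabla_\tau f\,\nabla_{\tau'}f$ at the four corners sum to $(\nabla_\tau\nabla_{\tau'}f)^2$. So the complete disjoint terms give $\mathcal H/4$. The other disjoint terms give the sum involving $\chi_x$.

The Laplacian $M$ of $K_{3,3}$ has eigenvalues $0,3,6$. The off-diagonal products on that graph therefore sum to
\[
\langle f,(M^2-2M)f\rangle\ge\langle f,Mf\rangle=\tfrac12\sum_{\gamma}\sum_\tau(\nabla_\tau f)^2 .
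\]
By \eqref{eq:triples}, the complete overlapping terms give at least $\frac12(N-2-36D)\mathcal D$. The incomplete ones give at least $-72D\mathcal D$.
\end{proof}

By Lemma~\ref{lem:conflict}, the last term is at least $-CgD\mathcal D$. Hence there is an absolute $c_1>0$ such that
\begin{equation}\label{eq:goal}
\E(\Lap f)^2\ge\frac N8\mathcal D
\end{equation}
whenever $gD\le c_1N$. It remains to prove \eqref{eq:goal} when $gD>c_1N$, which we assume for the next three lemmas. Then
\begin{equation}\label{eq:regime}
g>c_1/c_0\qquad\text{and}\qquad\log N\le Cg\log d .
\end{equation}
By taking $c_0$ small, we may assume that $g$ exceeds any given absolute constant.

We first replace obstructions by bridges. Both matrices below are indexed by the nontrivial transpositions that are valid at $x$.

\begin{lemma}\label{lem:bridges}
For every $x\in\Omega$, the operator norm of $\chi_x-w_x$ is at most $CD$.
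\end{lemma}

\begin{proof}
The matrix is symmetric, with entries bounded by $8$. Fix a row $\tau$, with old pairs $E_1,E_2$. If $\tau'$ touches $\tau$ and has a bridge to it, then each old pair of $\tau'$ equals, or lies within distance $g-2$ of, one of $E_1,E_2$. Together with Lemma~\ref{lem:conflict}, this shows that each row has $O(D)$ nonzero touching entries. We may disregard these. All other nonzero entries have $\ell(\tau,\tau')\le g-2$, so each row has $O(gD)$ of them.

Put $r=g/10$, and call a transposition \emph{tight} if its old pairs are within distance $r$ of each other. A row has $O(q^{g/2+r+1})$ nonzero entries in tight columns. Indeed, one old pair of $\tau'$ is within $(g-2)/2$ of $E_1$ or $E_2$, and the other is within $r$ of the first. By the Schur test, the part of the matrix lying in tight rows or columns has norm $O((gDq^{g/2+r+1})^{1/2})=O(D)$.

It remains to show that, for non-tight $\tau$, there are $O(D)$ non-tight, non-touching $\tau'$ with $\chi_x(\tau,\tau')\ne w_x(\tau,\tau')$. There are three cases.

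\emph{Case 1: $w_x=0$ and $\chi_x=1$.} Lemma~\ref{lem:conflict} gives $\ell\le g-3-r$. By \eqref{eq:two}, there are $O(gq^{g-r})=O(D)$ choices.

\emph{Case 2: $w_x\ge1$ and $\chi_x=0$.} Take shortest walks for a bridge. One of them uses an old pair, since otherwise they would close up to a nonbacktracking walk of length at most $g$ in $\tau\tau'x$. Label the pairs so that this walk joins $E_1$ to $F_1$. Extended by $E_1$ and $F_1$ it is a path, so the old pair it uses is $E_2$ or $F_2$.

If it uses $E_2$, then $\dist(E_2,F_1)+\dist(E_2,F_2)\le g-3-r$. If it uses $F_2$, then
\[
\dist(E_1,F_2)+\dist(E_2,F_2)+\dist(F_1,F_2)\le g-3 .
\]
One of the first two distances is at least $(r-1)/2$, because $\tau$ is not tight. So the other one and $\dist(F_1,F_2)$ have sum at most $g-2-r/2$. Either way, \eqref{eq:two} leaves $O(gq^{g-r/2})=O(D)$ choices.

\emph{Case 3: $w_x\ge2$.} Suppose two bridges both join $E_1$ to $F_1$ and $E_2$ to $F_2$, with walk lengths $i,j$ and $i',j'$. They give two different paths with first edge $E_1$ and last edge $F_1$. The union of these is not a forest, so $i+i'+2>g$. Likewise $j+j'+2>g$. This contradicts $i+j\le g-2$ and $i'+j'\le g-2$.

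Therefore both sums in the definition of $\ell(\tau,\tau')$ are at most $g-2$. It follows that some old pair $F$ of $\tau'$ satisfies
\begin{equation}\label{eq:F}
\dist(E_1,F)+\dist(E_2,F)\le g-2 .
\end{equation}
Let $s$ be the larger of these two distances. The other old pair of $\tau'$ is within $g-2-s$ of $E_1$ or $E_2$, so it has $O(Dq^{-s-1})$ choices. Let $n_s$ count the pairs $F$ that satisfy \eqref{eq:F} and have a given value of $s$. We must show that $\sum_sn_sq^{-s-1}=O(1)$.

We always have $n_s=O(q^{\min\{s,\,g-2-s\}+1})$, which handles $s>g/2-5$. Let $s\le g/2-5$, and fix endpoints $v_1,v_2,v$ of $E_1,E_2,F$. Geodesics from $v$ to $v_1$ and $v_2$ have length at most $s+2$, so their union is a tree. It contains a $v_1$--$v_2$ path of some length $\lambda$ with $r<\lambda\le2s+4$. The vertex $v$ lies within $s+2-\lfloor\lambda/2\rfloor$ of a middle vertex of that path.

Two vertices are joined by at most one path of length at most $g/2$. So a $v_1$--$v_2$ path of length $\lambda$ is determined by its first $(\lambda-\lfloor g/2\rfloor)_+$ edges. Hence
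\[
n_s\le Cq\sum_{r<\lambda\le2s+4}q^{s+2-\lfloor\lambda/2\rfloor+(\lambda-\lfloor g/2\rfloor)_+}
\le Cq^{s+1}\bigl(q^{3-r/2}+q^{s+5-g/2}\bigr).
\]
The required sum is therefore bounded.
\end{proof}

Next we compare distances with walk counts. For each pair of stubs $a,b$ with $\dist(a,b)\le g-2$, designate one shortest walk from $a$ to $b$. Call every other walk of length at most $g-2$ \emph{redundant}. Let $R_i(a)$ count the redundant walks of length $i$ from $a$, and put
\[
\Phi_a(x)=\sum_{i\le g-2}R_i(a)\,q^{-i-1}\le g .
\]
This quantity may be large at particular states. However, a redundant walk can be destroyed at any of order $g$ edges, and this is enough to control $\Phi_a$ in an averaged sense.

\begin{lemma}\label{lem:redundant}
If $\tau$ moves $a$, then $\displaystyle\E[\Phi_ah_\tau^2]\le\frac{CD}N\E h_\tau^2+\frac CN\mathcal H_\tau$.
\end{lemma}

\begin{proof}
Let $\tau$ be valid at $x$. Let $W$ be a redundant walk of length $i$ from $a$ to some stub $b$, and let $W'$ be the designated walk from $a$ to $b$. These are distinct paths with the same ends, so their symmetric difference has more than $g$ edges. Since $W'$ is no longer than $W$, more than $g/2$ of those edges lie in $W$.

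Choose such an edge $\{s,t\}$ that does not meet $\tau$, where $s$ comes first along $W$. Then choose a stub $s'$ that is close to $s$ in neither $x$ nor $\tau x$, and whose pair meets none of $W$, $W'$, $\tau$. There are at least $(g/3)(N/2)$ choices in all. Each gives a transposition $\tau'=\theta_{ss'}$ that is disjoint from $\tau$ and complete with it at $x$. Averaging over these choices,
\[
\Phi_a(x)h_\tau(x)^2\le\frac{12}{gN}\sum_{i,W}q^{-i-1}\sum_{\tau'}\bigl(h_\tau(\tau'x)^2+(\nabla_{\tau'}\nabla_\tau f(x))^2\bigr).
\]
Since $\Phi_a\le g$, the second derivatives contribute at most $12\mathcal H_\tau/N$ in expectation.

For the other terms, fix $i$ and $y=\tau'x$, and count the triples $(x,W,\tau')$. The walk $W'$ survives in $y$, so there are at most $2q^{i+1}$ choices for $b$. The two pieces of $W$ survive as walks from $a$ and from $b$ of total length $i-1$. They have at most $iq^{i+1}$ choices and determine $s$ and $t$. Then $s'$ is the partner of $t$ in $y$, which determines $x$. The total coefficient of $h_\tau(y)^2$ is at most
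\[
\frac{24}{gN}\sum_{i\le g-2}iq^{i+1}\le \frac{CD}{N}.\qedhere
\]
\end{proof}

Put $\delta=10^{-3}$. Let $\mathcal B\subseteq\Omega$ consist of the pairings whose graphs satisfy the hypothesis of Theorem~\ref{thm:cheeger}. The next lemma shows that a function can concentrate on this bad set only if it has large energy.

\begin{lemma}\label{lem:escape}
Every $h:\Omega\to\mathbb R$ satisfies $\displaystyle\E[\mathbf 1_{\mathcal B}h^2]\le\frac{2\En(h,h)}{g^2N}+\frac{\E h^2}g$.
\end{lemma}

\begin{proof}
Let $X_t$ be the chain generated by $-\Lap$, from an arbitrary starting state. We first bound the probability that it contains given pairs, then the probability that it lies in $\mathcal B$.

For a partial pairing $T$ with $r\le(1-\delta)N/2$ pairs, let $p_T(t)=\Prob(T\subseteq X_t)$. At a pairing containing $T$, the transpositions that destroy $T$ are of two kinds. There are $2r(N-2r)$ that move one stub of $T$, and $2r(r-1)$ \emph{inner} ones that move two. At most $18rD$ of these are invalid. Bounding the rates of entry by those of the unrestricted walk, we get
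\[
p_T'\le2\sum_{e\in T}(p_{T\setminus\{e\}}-p_T)+\sum_{\tau\text{ inner}}p_{\tau T}-2r(N-r-1-9D)\,p_T .
\]
The off-diagonal coefficients are nonnegative. By comparison, $p_T\le v_r$ for any functions with $v_0=1$, $v_r(0)\ge1$ and
\[
v_r'\ge2r\bigl(v_{r-1}-(N-2r+1-9D)v_r\bigr).
\]
We may assume $9D\le\delta^2N/2$, and then
\[
v_r(t)=(1+Ne^{-\delta Nt})^r\prod_{i=1}^r(N-2i+1-9D)^{-1}
\]
is such a family. At time $t_*=2\log N/(\delta N)$ this gives
\begin{equation}\label{eq:spread}
p_T(t_*)\le2e^{\delta r}\,\frac{(N-2r-1)!!}{(N-1)!!}.
\end{equation}

Suppose $X_{t_*}\in\mathcal B$. Take $U$ from Theorem~\ref{thm:cheeger}, and put $u=d|U|$. By Theorem~\ref{thm:moore},
\[
u\ge u_0:=d(3/2)^{\lfloor g/2\rfloor}.
\]
Put $r=\lfloor(1-\delta)u/2\rfloor$, $\alpha=u/N$ and $\beta=2r/N$. Since $u_0$ is large, $(1-2\delta)\alpha\le\beta\le\alpha$.

Let $H$ be the binary entropy function. Put $\Psi(\alpha)=H(\alpha)$ in case (a), and $\Psi(\alpha)=H(\alpha)+\alpha\log2$ in case (b). In both cases $\Psi(\alpha)\ge\alpha\log2$, and concavity gives $\Psi(\beta)\ge(1-2\delta)\Psi(\alpha)$.

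For a given $u$, there are at most $e^{n\Psi(\alpha)}\le e^{N\Psi(\alpha)/3}$ choices of $U$, including its split in case (b). The pairing contains $r$ pairs of the prescribed kind. Their stubs can be chosen in at most $e^{uH(2\delta)}$ ways. They can be paired in $(2r-1)!!$ ways in case (a), and in $r!\le(2r+1)2^{-r}(2r-1)!!$ ways in case (b). Moreover,
\[
\frac{(2r-1)!!\,(N-2r-1)!!}{(N-1)!!}=\binom{N/2}{r}\Big/\binom N{2r}\le(N+1)e^{-NH(\beta)/2}.
\]
By \eqref{eq:spread}, each case and each value of $u$ has probability at most
\[
2(N+1)^2\exp\bigl(-(\tfrac16-\delta)N\Psi(\alpha)+uH(2\delta)+\delta u\bigr)\le2(N+1)^2e^{-u/20}.
\]
Hence $\Prob(X_{t_*}\in\mathcal B)\le p:=4n(N+1)^2e^{-u_0/20}$ from every starting state.

Finally, write $h=h_1+h_2$, where $h_1$ is the projection of $h$ onto the eigenspaces of $\Lap$ with eigenvalue at most $g^2N$. Then $\E h_2^2\le\En(h,h)/(g^2N)$. Also $h_1=e^{-t_*\Lap}h_3$ for a function $h_3$ with $\E h_3^2\le e^{2t_*g^2N}\E h^2$. Jensen's inequality and reversibility give
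\[
\E[\mathbf 1_{\mathcal B}h_1^2]\le\E[h_3^2\,e^{-t_*\Lap}\mathbf 1_{\mathcal B}]\le p\,e^{4g^2\log N/\delta}\,\E h^2 .
\]
By \eqref{eq:regime}, the coefficient is at most $\exp(Cg^3\log d-u_0/20)$. For large $g$ this is at most $1/(2g)$. The lemma follows from $h^2\le2h_1^2+2h_2^2$.
\end{proof}

We can now assemble these estimates.

\begin{proof}[Proof of Theorem~\ref{thm:pairing-gap}]
The statement about the kernel is Lemma~\ref{lem:connected}. For the rest it suffices to prove \eqref{eq:goal} and apply it to eigenfunctions. We may assume $gD>c_1N$.

Fix $x$. For $b\notin\{a,\bar a\}$, let $\xi(a,b)=h_{\theta_{a\bar b}}(x)$, the increment of $f$ under the switch that creates $\{a,b\}$. Put $\xi(a,b)=0$ otherwise. Then $\xi$ is symmetric and $\|\xi\|^2=2\sum_\tau h_\tau^2$. Let $S_i(a,a')$ be the indicator that $\dist(a,a')=i$. Each new pair arises from two transpositions, and each bridge has two orientations, so
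\[
\sum_{\tau,\tau'}w_x(\tau,\tau')h_\tau h_{\tau'}=2\sum_{i+j\le g-2}\langle\xi,(S_i\otimes S_j)\xi\rangle .
\]

Let $B_i(a,a')$ count the walks of length $i$ from $a$ to $a'$. The matrix $B_i-S_i$ is symmetric and nonnegative, with row sums $R_i(a)$. Hence $\sum_{i+j\le g-2}(B_i\otimes B_j-S_i\otimes S_j)$ is symmetric and nonnegative, and its row sum at $(a,b)$ is at most $2D(\Phi_a+\Phi_b)$. By the symmetry of $\xi$, replacing each $S_i$ by $B_i$ changes the quadratic form by at most
\begin{equation}\label{eq:err}
CD\sum_{\tau=\theta_{ab}}(\Phi_a+\Phi_b)h_\tau^2 .
\end{equation}

We now bound $\mathbf B=\sum_{i+j\le g-2}B_i\otimes B_j$ from below. Its norm is always at most $2gD$. Suppose $x\notin\mathcal B$. Let $X$ be the permutation matrix of $x$, let $\Pi$ average over the stubs at each vertex, and put $V=d\Pi-\mathbf I$. Then
\[
B_i=V(XV)^i,\qquad V/q=(1-1/q)\Pi+(1/q)(2\Pi-\mathbf I).
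\]
So $VXV/q^2$ is a convex combination of contractions in which $\Pi X\Pi$ has weight at least $1/4$. On the range of $\Pi$, the operator $\Pi X\Pi$ is the normalized adjacency matrix. Therefore $VXV/q^2$ has norm at most $1-\delta^2/8$ on the complement of the constants.

It follows that $B_i=q^{i+1}(J+Z_i)$, where $J$ projects onto the constants and $\|Z_i\|\le C\rho^i$ for an absolute constant $\rho<1$. The term $J\otimes J$ is positive semidefinite. All the other terms of $\mathbf B$ have total norm at most
\[
C\sum_{i+j\le g-2}q^{i+j+2}(\rho^i+\rho^j)\le CD .
\]
Thus, for every $x\in\Omega$,
\[
\langle\xi,\mathbf B\xi\rangle\ge-CD(1+g\mathbf 1_{\mathcal B}(x))\|\xi\|^2 .
\]
Combine this with Lemma~\ref{lem:bridges}, and apply Lemma~\ref{lem:redundant} to \eqref{eq:err}:
\begin{equation}\label{eq:almost}
\E\sum_{\tau,\tau'}\chi_xh_\tau h_{\tau'}\ge-CD\mathcal D-\frac{CD}N\mathcal H-CgD\sum_\tau\E[\mathbf 1_{\mathcal B}h_\tau^2].
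\end{equation}

To absorb the last term we apply Lemma~\ref{lem:escape} to each $h_\tau$. In $\En(h_\tau,h_\tau)$, the moves that are disjoint from $\tau$ and complete with it contribute $\mathcal H_\tau/2$. At a state where $\tau$ is valid there are at most $2N+CgD$ other moves, by Lemma~\ref{lem:conflict}. A move between two states where $\tau$ is invalid contributes nothing. Hence
\[
\sum_\tau\En(h_\tau,h_\tau)\le\tfrac12\mathcal H+C(N+gD)\mathcal D .
\]
Lemma~\ref{lem:escape} now shows that the last term of \eqref{eq:almost} is also at least $-CD\mathcal D-CD\mathcal H/N$. By Lemma~\ref{lem:bochner},
\[
\E(\Lap f)^2\ge\Bigl(\frac N4-CD\Bigr)\mathcal D+\Bigl(\frac14-\frac{CD}N\Bigr)\mathcal H .
\]
For sufficiently small $c_0$, this is at least $N\mathcal D/8$.
\end{proof}

\section{Mixing times on pairings}\label{sec:mixing}

Let $\mathbf P=\mathbf I-\Lap/(2m(m-1))$. This stochastic matrix proposes a uniformly random nontrivial transposition and rejects it if it is invalid. Let $\widehat{\mathbf S}=(\mathbf I+\mathbf P)/2$.

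\begin{theorem}\label{thm:pairing-mix}
Under the hypothesis of Theorem~\ref{thm:mix}, $\tmix(\widehat{\mathbf S})\le Cm\log m$.
\end{theorem}

We first carry out the local-to-global step.

\begin{proof}[Proof of Corollary~\ref{cor:mlsi}]
Let $k_0=\lceil Cg^2D\Lambda^2\rceil$ be the cutoff in Theorem~\ref{thm:deep}. Since $g\le2\Lambda\le4\log n$, the hypothesis ensures that $k_0\le m/\Lambda$.

Choose $x\in\Omega$ uniformly and order its pairs uniformly. Let $\sigma_k$ consist of the first $m-k$ pairs. Given $\sigma_k$, the pairing is uniform on $\Omega_{\sigma_k}$, and the next pair is $e$ with probability $\mu_e/k$. The chain rule for entropy gives
\[
\Ent f=\E\,\Ent_{\sigma_{k_0}}f+\sum_{k=k_0+1}^m\E\Bigl[\frac{\E_{\sigma_k}f}{k}\sum_e\nu_e\log\frac{\nu_e}{\mu_e}\Bigr].
\]
In each summand, the marginals refer to $\sigma_k$ and to the normalized restriction of $f$. Restrictions of $f$ are regular, and $I_\sigma$ is homogeneous of degree one. Theorem~\ref{thm:deep} therefore yields
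\[
\Ent f\le\frac{C\Lambda}{k_0}\E I_{\sigma_{k_0}}(f)+\sum_{k>k_0}\frac C{k^2}\E I_{\sigma_k}(f).
\]
A nontrivial transposition is available in the link of $\sigma_k$ exactly when both of its old pairs are free. Hence
\[
\E I_{\sigma_k}(f)=\frac{k(k-1)}{m(m-1)}I(f)\le\frac{k^2}{m^2}I(f).
\]
We conclude that $\Ent f\le C(\Lambda k_0+m)I(f)/m^2\le CI(f)/m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairing-mix}]
Let $f_*$ be the density of a point mass, and put
\[
f=(1-1/m)\sum_{j\ge0}m^{-j}\mathbf P^jf_* .
\]
This density is positive by Lemma~\ref{lem:connected}, and it is within $1/m$ of $f_*$ in total variation. It satisfies $\mathbf Pf\le mf$, and so does $f_t=e^{-t\Lap}f$. Neighboring values of $f_t$ therefore have ratio at most $2m^3$, so $f_t$ is regular.

By Corollary~\ref{cor:mlsi},
\[
\Ent f_t\le e^{-cmt}\log|\Omega|\le e^{-cmt}m\log N .
\]
By Pinsker's inequality, there is an integer $s=\Theta(m\log m)$ such that a $\mathrm{Poisson}(s)$ number of steps of $\mathbf P$ brings any starting state within $1/8$ of uniform. The same holds after $s$ further steps.

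Now $\widehat{\mathbf S}^{4s}$ performs a $\mathrm{Binomial}(4s,1/2)$ number of steps of $\mathbf P$. By the local limit theorem, this number is within $1/8$ in total variation of $s+\mathrm{Poisson}(s)$ when $s$ is large; compare~\cite[Theorem~20.3]{LPW}. Thus $\tmix(\widehat{\mathbf S})\le4s$.
\end{proof}

\section{From pairings to graphs}\label{sec:graphs}

Every graph in $\mathcal G$ arises from exactly $(d!)^n$ pairings in $\Omega$. Each of the two rewirings of two edges corresponds to two nontrivial transpositions. So $\widehat{\mathbf S}$ projects to $\mathbf S$, and the uniform law projects to the uniform law. Eigenfunctions of $\mathbf S$ lift to eigenfunctions of $\widehat{\mathbf S}$, and projection does not increase total variation distance.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Theorem~\ref{thm:pairing-gap} gives irreducibility and
\[
1-\lambda_2(\mathbf S)\ge\frac{N/4}{4m(m-1)}\ge\frac1{8m}.
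\]
For the upper bound, test the variational formula on the indicator of a fixed edge. By symmetry, that edge is present with probability $p=d/(n-1)\le1/2$. When present, it is selected with probability $1/m$ in each step. The indicator has energy at most $p/m$ and variance $p(1-p)$, so the gap is at most $2/m$.

The chain is lazy and $|\mathcal G|\le N^m$. By the standard spectral bound~\cite[Chapter~12]{LPW}, it is within $\varepsilon$ of uniform after $\lceil8m(m\log N+\log(1/\varepsilon))\rceil$ steps. Lemma~\ref{lem:connected} supplies a starting state, and each step takes polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
The upper bound follows from Theorem~\ref{thm:pairing-mix}. The lower bound holds under the weaker hypothesis of Theorem~\ref{thm:gap}, which already makes $m$ large.

Store the edges in $m$ slots, and write the outcome of each switch into the two selected slots. Let $t=\lfloor m\log m/10\rfloor$. A given slot is never selected in $t$ steps with probability $(1-1/m)^t\ge m^{-1/5}$. For two given slots, the corresponding probability is
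\[
\Bigl(1-\frac2m+\frac1{m(m-1)}\Bigr)^t=(1+o(1))\Bigl(1-\frac1m\Bigr)^{2t}.
\]
By Chebyshev's inequality, with probability $1-o(1)$ the graph at time $t$ still has at least $m^{3/4}$ of its initial edges.

A uniform member of $\mathcal G$ has $md/(n-1)\le d^2$ of those edges in expectation. Since $g\ge3$, we have $d^2=O(m^{2/3})$. By Markov's inequality, the two laws are at total variation distance $1-o(1)$, so $\tmix(\mathbf S)>t$.
\end{proof}

\end{document}
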